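\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\w}{\omega}
\theoremstyle{definition}
\newtheorem{de}{Definition}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{theo}{Theorem}

\begin{document}
\title{Conformally flat Lorentzian circle bundles\\ with prescribed holonomy in $SO(2,3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a rank two counterpart of the monodromy theorem of Gallo, Kapovich and Marden: almost every representation of a closed surface group in $Sp(4,\R)$ is the holonomy of a conformally flat Lorentzian structure on a circle bundle over the surface. Every strongly irreducible representation in $SO_0(2,3)$ becomes such a holonomy on a finite cover. The proof glues solid tori along an ideal triangulation and uses the Arf invariant to close up the result. As an application we determine the strongly irreducible conformal holonomy groups of closed Lorentzian $3$-manifolds that lie in $SO_0(2,3)$. They are $SO_0(2,3)$ itself and all its finitely generated strongly irreducible subgroups.\\[1mm]
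{\em MSC:} 57M50; 53C29; 53C18; 53C50; 22E40.\\[1mm]
{\em Keywords:} Conformal holonomy; Einstein universe; surface group representations; grafting; photons.
\end{abstract}

\section{Background, results, and applications}

A basic question about any geometry is which groups and representations occur as its holonomy. For Lorentzian conformal structures in dimension three the holonomy acts on $\R^{2,3}$. Di Scala and Leistner \cite{DL} showed that the only connected subgroups of $SO(2,3)$ acting irreducibly are $SO_0(2,3)$ and, up to conjugacy, one copy of $SO_0(1,2)$. They left open whether the second is a conformal holonomy group. With Alt they later proved that its Lie algebra is not a conformal holonomy algebra \cite{ADL}, and Hammerl \cite{Ham} has recently classified all Lorentzian conformal holonomy algebras. These results concern the identity component of the holonomy group. On a closed manifold the fundamental group contributes as well, and the problem becomes global.

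The model answer to such a global problem is the theorem of Gallo, Kapovich and Marden \cite{GKM}. A representation of a closed surface group in $SO_0(1,3)=PSL(2,\C)$ is the holonomy of a complex projective structure if and only if it is non-elementary and lifts to $SL(2,\C)$. In higher rank, geometric structures have mainly been attached to {\em Anosov} representations \cite{GW}. For example, Hitchin representations in $SO_0(2,3)$ are holonomies of conformally flat Lorentzian structures on circle bundles \cite{GW,CTT}. Other closed examples are the Kleinian manifolds of \cite{Fra}. These constructions rely on the discreteness of the holonomy. We will show that for $SO_0(2,3)$ almost no condition is needed.

Let $\Sigma$ be a closed oriented surface of genus at least two, and put $\Pi=\pi_1(\Sigma)$. We write $G=Sp(4,\R)$, so that $G/\{\pm1\}=SO_0(2,3)$. A representation $\Pi\to SO_0(2,3)$ is {\em realised} if some principal circle bundle $M\to\Sigma$ carries a conformally flat Lorentzian structure whose holonomy is the composition $\pi_1(M)\to\Pi\to SO_0(2,3)$. A representation in $G$ is realised if its projection is. A subgroup of $SO_0(2,3)$ is {\em strongly irreducible} if the identity component of its Zariski closure acts irreducibly on $\R^{2,3}$. Finally, let $\mathcal R\subset\mathrm{Hom}(\Pi,G)$ be the set of representations with finite centraliser. It is a manifold \cite{Gol84} and contains all Zariski dense representations.

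\begin{theo}\label{main}
\begin{enumerate}
\item The realised representations contain an open subset of $\mathcal R$ of full Lebesgue measure.
\item Every representation $\Pi\to SO_0(2,3)$ with strongly irreducible image is realised after passing to a finite cover of $\Sigma$.
\item A representation whose image is a Zariski dense subgroup of the irreducible $SO_0(1,2)$ is realised with standard fibres if and only if it lifts to $G$.
\end{enumerate}
\end{theo}

Having {\em standard fibres} means that a framed fibre develops, up to isotopy, to a closed light-like geodesic with its natural framing (Definition \ref{standard}). All our circle bundles have this property.

As far as we know, this is the first theorem of Gallo--Kapovich--Marden type for closed manifolds modelled on a flag manifold of a simple group of higher rank. It falls short of an exact description: we do not determine the null set left out in the first part. Our method needs a simple closed curve with proximal image, and we do not know whether every Zariski dense representation has one. For holonomy {\em groups} there is no exceptional set.

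\begin{theo}\label{groups}
A strongly irreducible subgroup of $SO_0(2,3)$ is the conformal holonomy group of a closed connected Lorentzian $3$-manifold if and only if it is finitely generated or equal to $SO_0(2,3)$.
\end{theo}

Applying this to a finitely generated dense subgroup of $SO_0(1,2)$, we find that the exceptional group of \cite{DL}, although excluded locally, reappears globally.

\begin{cor}
There is a closed Lorentzian $3$-manifold whose conformal holonomy group has the irreducible $SO_0(1,2)\subset SO_0(2,3)$ as its closure.
\end{cor}

Both theorems come from one criterion. Let $\w$ be the symplectic form on $V=\R^4$. Two points $v,w\in\PP(V)$ are {\em transverse} if $\w(v,w)\neq0$. An element $g\in G$ is {\em proximal} if it has only one eigenvalue of maximal modulus, counted with multiplicity. Its attracting and repelling points $g^+,g^-\in\PP(V)$ are then transverse.

Let $c=c_1\cup\dots\cup c_q$, $q\geq 1$, be a union of disjoint, non-parallel, essential simple closed curves on $\Sigma$. Let $B$ be the compact surface obtained by cutting $\Sigma$ along $c$, and $\wt B$ the surface obtained by cutting the universal cover along the preimage of $c$. A {\em triangulation} of $B$ is a system of disjoint essential arcs, called edges, which cut $B$ into hexagons. It is {\em balanced} if the edges can be given positive integer weights such that, for each $j$, the weighted numbers of ends of edges on the two sides of $c_j$ agree.

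Suppose that $\rho:\Pi\to G$ maps each $c_j$ to a proximal element. Label the boundary lines of $\wt B$ equivariantly, so that the two sides of a lift of $c_j$ with stabiliser $\langle\gamma\rangle$ receive the labels $\rho(\gamma)^+$ and $\rho(\gamma)^-$, in either order. The triangulation is {\em transverse} if, for some such labelling, the two labels at the ends of each lifted edge are transverse.

\begin{theo}\label{criterion}
A representation $\rho:\Pi\to G$ that admits a balanced transverse triangulation is realised with standard fibres.
\end{theo}

The proofs have three main steps:
\begin{enumerate}
\item The points of $\PP(V)$ parametrise the light-like geodesics of the model space. We show that any three disjoint ones are isotopic to fibres of a fixed circle fibration. This gives a structure on a circle bundle over $B$.
\item Each boundary torus has a winding number, and the two tori along $c_j$ can be glued when these numbers agree. The only obstruction to making them agree is a parity. It vanishes because the boundary of a spin $3$-manifold has Arf invariant zero.
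\item We find balanced transverse triangulations. For generic representations the key point is that a Maslov index forces some simple closed curve to be proximal.
\end{enumerate}

Several ingredients have two-dimensional models. Labelled triangulations are those of Fock and Goncharov \cite{FG}. Building projective structures from them by inserting lunes is Thurston's grafting, as used by Gupta and Mj \cite{GM,Gup}. Matching winding numbers along curves, with an obstruction modulo two, is the scheme of \cite{GKM}. For maximal representations, photon structures were assembled along ideal triangles in \cite{MV}. The new difficulty is that the holonomy preserves no fibration of the model, so that the fibrations of adjacent pieces do not match.

\section{Geometric preliminaries}

\subsection{The symplectic model of the Einstein universe}\label{model}

Let $E$ be the space of oriented Lagrangian planes in $V$. It is the space of null rays in $\ker\w\subset\Lambda^2V$, a copy of $\R^{2,3}$, and so it is the three-dimensional Einstein universe; see \cite{primer}. An oriented and time-oriented conformally flat Lorentzian $3$-manifold is a manifold modelled on $(SO_0(2,3),E)$. The image of its holonomy representation is its conformal holonomy group.

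For $v\in\PP(V)$, the {\em photon} $\Delta_v\subset E$ is the circle of oriented Lagrangian planes containing $v$. Two photons $\Delta_v$, $\Delta_w$ are disjoint if and only if $v$ and $w$ are transverse.

Write $V=U\oplus W$ as an orthogonal sum of planes with symplectic bases $e_1,e_2$ and $f_1,f_2$, and identify $W$ with $\C$. The points of $E$ are the rays spanned by
\[
s(e_1\wedge e_2-f_1\wedge f_2)+e_1\wedge x+e_2\wedge y,\qquad x,y\in W,\quad s^2+\det(x,y)=0 .
\]
With $z_\pm=(y\pm \mathrm{i}x)/2$ the equation reads $s^2+|z_+|^2=|z_-|^2$. Normalising $z_-=e^{\mathrm{i}\theta}$ gives a diffeomorphism
\[
E\longrightarrow S^2\times S^1,\qquad (s,x,y)\longmapsto \big((s,z_+\ol{z_-}),\theta\big).
\]
The circle $SO(W)\subset G$ acts by rotating the second factor. Its orbits will be called {\em fibres}. The fibres over the great circle $\{s=0\}$ are exactly the photons $\Delta_u$ with $u\in\PP(U)$, so we identify this circle with $\PP(U)$. The group $SL(U)\subset G$ commutes with $SO(W)$. It therefore acts on $S^2$, and it preserves both hemispheres $\{\pm s\geq0\}$.

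The photons $\Delta_1=\Delta_{e_1}=\{y=0\}$ and $\Delta_2=\Delta_{e_2}=\{x=0\}$ lie over antipodal points. Take polar coordinates $(r,\psi)$ on $S^2$ with these points at $r=0$ and $r=\pi$, such that $\{s=0\}$ consists of the meridians $\psi=0$ and $\psi=\pi$. By {\em blowing up} a curve we mean replacing it by its bundle of normal rays. Diffeomorphisms lift to blow-ups. Blowing up $\Delta_1$ and $\Delta_2$ gives a compact manifold with an infinite cyclic cover,
\[
E_{12}=[0,\pi]\times\R/2\pi\Z\times S^1,\qquad \wt E_{12}=[0,\pi]\times\R\times S^1 ,
\]
with coordinates $(r,\psi,\theta)$. We write $\partial_1$, $\partial_2$ for the boundary components $r=0$, $r=\pi$, and $m$ for the deck transformation $\psi\mapsto\psi+2\pi$.

The stabiliser in $G$ of the pair of points $(e_1,e_2)$ is $\pm L$, where
\[
L=\{\mathrm{diag}(\lambda,\lambda^{-1})\oplus A\mid \lambda>0,\ A\in SL(W)\}
\]
acts by $(s,x,y)\mapsto(s,\lambda Ax,\lambda^{-1}Ay)$. Being connected, $L$ preserves each of the annuli $\psi=0$ and $\psi=\pi$. So each $g\in\pm L$ has a lift $\wt g$ to $\wt E_{12}$ which commutes with $m$ and preserves every slab $j\pi\leq\psi\leq(j+1)\pi$. For $k\geq1$ we obtain a compact manifold
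\[
Y(g,k)=\wt E_{12}/\langle \wt g\,m^k\rangle .
\]
These manifolds form a smooth family in $g$. Deforming $g$ to $\pm1$ shows that $Y(g,k)\cong T^2\times[0,1]$.

\begin{lem}\label{push}
Let $g$ be proximal with $\{g^+,g^-\}=\{e_1,e_2\}$, and let $O_i$ be an open neighbourhood of $\partial_i$ in $Y=Y(g,k)$. Then some power of $m$ maps $Y\setminus O_1$ into $O_2$.
\end{lem}

\begin{proof}
Suppose that $g^+=e_2$. Then $\lambda^{-1}$ exceeds the spectral radii of $A$ and $A^{-1}$. By the formula for the action, $r\circ g^n\to\pi$ as $n\to\infty$, uniformly on compact subsets of $E\setminus\Delta_1$. If $g^-=e_2$ the same holds as $n\to-\infty$. So a power of $\wt g$ has the required property, and $\wt g$ acts on $Y$ as $m^{-k}$.
\end{proof}

\subsection{Isotopies of photons}

Let $u=(u_1,\dots,u_k)$ and $v=(v_1,\dots,v_k)$ be {\em transverse tuples}, that is, tuples of pairwise transverse points. A diffeomorphism $h$ of $E$ {\em carries $u$ to $v$} if there are an isotopy $h_t$ from the identity to $h$ and a smooth path $v(t)$ of transverse tuples from $u$ to $v$ with $h_t(\Delta_{u_i})=\Delta_{v_i(t)}$ for all $i$ and $t$. This notion is compatible with compositions, inverses and subtuples. Every $g\in G$ carries $u$ to $gu$.

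\begin{lem}\label{carry}
\begin{enumerate}
\item For every transverse triple $v$ there is a diffeomorphism carrying a triple in $\PP(U)$ to $v$.
\item If $k\leq2$, any two diffeomorphisms carrying $u$ to $v$ are joined by a smooth path of such diffeomorphisms.
\end{enumerate}
\end{lem}

\begin{proof}
As $G$ is transitive on transverse pairs, we may assume that $v=(e_1,e_2,ae_1+be_2+w)$ with $ab\neq0$ and $w\in W$. The triple stays transverse when $w$ is scaled to zero. The three photons then stay disjoint, and the isotopy extension theorem proves the first claim.

For the second it suffices to join a diffeomorphism $h$ carrying $u$ to $u$ to the identity. Take $h_t$ and $v(t)$ as in the definition. By transitivity, $v(t)=g_tu$ for a smooth path $g_t$ in $G$ with $g_0=1$. The path $g_t^{-1}h_t$ joins the identity to $g_1^{-1}h$ and preserves each $\Delta_{u_i}$. The element $g_1$ lies in the stabiliser of $u$. For $k=2$ this is conjugate to $\pm L$, and for $k=1$ to the semidirect product of $\pm L$ with a Heisenberg group. In both cases it is connected modulo $-1$, which acts trivially on $E$.
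\end{proof}

\subsection{An invariant spin structure}\label{spin}

We have $TE=\mathrm{Sym}^2\mathcal L^*$, where $\mathcal L$ is the tautological oriented plane bundle. The corresponding homomorphism $GL^+(2,\R)\to GL^+(3,\R)$ doubles rotation angles. Hence it lifts to the double cover of $GL^+(3,\R)$, and the lift sends $-1$ to the non-trivial element over the identity. Thus $E$ has a spin structure on which $G$ acts, with $-1$ acting as the deck transformation. Since $SO(W)$ is a circle in $G$, an $SO(W)$-invariant framing along a fibre lifts to a closed loop of spin frames.

\begin{de}\label{standard}
A conformally flat circle bundle has {\em standard fibres} if, near some fibre, its developing map is an $S^1$-equivariant open embedding into $E$ followed by a diffeomorphism of $E$ isotopic to the identity.
\end{de}

Recall that the Arf invariant of a closed spin surface is a spin bordism invariant with values in $\Z/2$. For a torus it is $1$ exactly when the translation invariant framing lifts to closed loops along both generating circles; see \cite{Kir}.

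For $g\in\pm L$, pull the spin structure of $E$ back to the interior of $\wt E_{12}$ and let $\wt g\,m^k$ act on it through $g$. This gives a spin structure on the interior of $Y(g,k)$. Let $\mathrm{Arf}(g,k)$ be the Arf invariant of a torus parallel to the boundary.

\begin{lem}\label{arf}
$\mathrm{Arf}(g,k)-\mathrm{Arf}(g,k')\equiv k-k' \pmod 2$.
\end{lem}

\begin{proof}
The invariant is locally constant in $g$, so we may take $g=\pm1$. Consider the framing $(\partial/\partial r,\partial/\partial\psi,\partial/\partial\theta)$. It lifts to a closed loop along a $\theta$-circle. Along one turn in $\psi$ it rotates once relative to a framing that extends over a disc in $S^2$. So it lifts to a closed loop along the $\psi$-circle of $Y(g,k)$ if and only if $g=(-1)^k$.
\end{proof}

\section{Circle bundles from transverse triangulations}

In this section we prove Theorem \ref{criterion}. Fix $\rho$, a labelling and a balanced transverse triangulation. The group $\Pi$ acts freely on the hexagons and on the edges of $\wt B$. We make all choices for one representative of each orbit and transport them by $\rho$.

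\subsection{Hexagons and lunes}

Let $\tau$ be a hexagon of $\wt B$. Its labels, in the cyclic order given by the orientation, form a transverse triple $v$. By Lemma \ref{carry} there is a diffeomorphism $h_\tau$ carrying a triple $u$ in $\PP(U)$ to $v$. Exactly one of the hemispheres $\{\pm s\geq0\}$ has an oriented boundary which meets $u_1,u_2,u_3$ in this cyclic order. Blowing up these three points turns it into a hexagon $D_\tau$. We attach to $\tau$ the block $D_\tau\times S^1$, with the map to $E$ given by $h_\tau$.

Now let an edge with labels $v_1,v_2$ separate $\tau$ from $\tau'$. Choose $a,a'\in SL(U)$ such that $h_\tau a$ and $h_{\tau'}a'$ both carry $(e_1,e_2)$ to $(v_1,v_2)$. The sides of $a^{-1}D_\tau$ and $a'^{-1}D_{\tau'}$ corresponding to the edge are meridians $\psi=\psi_0$ and $\psi=\psi_1$. The two hexagons induce opposite orientations on the edge. So, after exchanging their names if necessary, the first lies on the side $\psi\leq\psi_0$ of its meridian and the second on the side $\psi\geq\psi_1$.

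By Lemma \ref{carry} there is a path $h_t$, $0\leq t\leq1$, from $h_\tau a$ to $h_{\tau'}a'$ of diffeomorphisms carrying $(e_1,e_2)$ to $(v_1,v_2)$. Choose real representatives with $\psi_1-\psi_0$ large, and a function $t:[\psi_0,\psi_1]\to[0,1]$ with small derivative which is $0$ near $\psi_0$ and $1$ near $\psi_1$. We attach to the edge the {\em lune} $[0,\pi]\times[\psi_0,\psi_1]\times S^1$, with the map
\[
F(r,\psi,\theta)=h_{t(\psi)}(r,\psi,\theta)
\]
to the blow-up of $E$ along $\Delta_{v_1}\cup\Delta_{v_2}$. We have
\[
dF=dh_t\circ\big(\mathrm{Id}+t'(\psi)\,d\psi\otimes X_t\big),\qquad X_t=(dh_t)^{-1}\frac{\partial h_t}{\partial t}.
\]
The vector fields $X_t$ are uniformly bounded on the compact manifold $E_{12}$. Hence $F$ is an orientation preserving local diffeomorphism, up to the boundary, once $t'$ is small enough.

We glue the ends of the lune to the two blocks by $a$ and $a'$. These gluings commute with the circle action. The maps fit together smoothly, because $F$ equals $h_\tau a$ and $h_{\tau'}a'$ near the two ends. The result is a principal circle bundle $\wt N$ over $\wt B$, with its edges thickened to rectangles, and a $\rho$-equivariant map $\mathrm{dev}:\wt N\to E$. This map is a local diffeomorphism on the interior. Near the cylinder over a boundary line with label $v$, it lifts to a local diffeomorphism into the blow-up of $E$ along $\Delta_v$, taking boundary to boundary. The quotient $N=\wt N/\Pi$ is compact.

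We keep one freedom. At any edge we may {\em add a turn}, by inserting in $[\psi_0,\psi_1]$ an interval of length $2\pi$ at a place where $t$ is constant.

\subsection{Winding numbers of the boundary tori}

Fix a lift of $c_j$, with stabiliser $\langle\gamma\rangle$, and let $C_1,C_2$ be the boundary cylinders of $\wt N$ over its two sides. After conjugation their labels are $e_1,e_2$, so that $g=\rho(\gamma)\in\pm L$. Since $\gamma$ acts cocompactly on $C_i$, a sufficiently thin invariant collar of $C_i$ develops away from the other photon. It therefore maps to $E_{12}$.

Each fibre of $C_i$ develops to the image of a $\theta$-circle under a diffeomorphism that carries some $u\in\PP(U)$ to $e_i$. An element of $SL(U)$ also carries $u$ to $e_i$, and it maps $\theta$-circles to $\theta$-circles. By Lemma \ref{carry} for $k=1$, the fibres of $C_i$ thus develop to embedded circles which are isotopic in $\partial_i$ to the oriented $\theta$-circles. In particular, the collar of $C_i$ lifts to $\wt E_{12}$. The lift intertwines $\gamma$ with $\wt g\,m^{k_i}$ for some integer $k_i$, the {\em winding number}.

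The lifted map $C_i\to\partial_i=\R\times S^1$ is a local diffeomorphism which embeds every fibre as an essential circle. Such a circle separates the annulus, and nearby fibres develop to opposite sides of it. The circles therefore move strictly monotonically, and the map is injective.

We choose the generator $\gamma$ so that along $C_1$ they move towards the end $\psi=+\infty$ as we travel in the direction of $\gamma$. Then the same holds along $C_2$. Indeed, both maps preserve the boundary orientation and the orientation of the fibres. The two sides of $c_j$ induce opposite orientations on it, just as $\partial_1$ and $\partial_2$ do on the $\psi$-axis. Consequently, adding a turn at an edge of $B$ increases each winding number by the number of ends of that edge on the corresponding boundary circle.

By adding turns we make all winding numbers positive. Then the torus $C_i/\langle\gamma\rangle$ maps to $\partial_iY(g,k_i)$ by an injective local diffeomorphism, hence by a diffeomorphism. This proves the following.

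\begin{lem}\label{collar}
The developing map identifies a collar of the boundary torus $C_i/\langle\gamma\rangle$ of $N$ with a collar of $\partial_i$ in $Y(g,k_i)$. The fibres of $N$ are homotopic there to the oriented $\theta$-circles.
\end{lem}

\begin{prop}\label{match}
After adding turns, $k_1=k_2$ for every curve $c_j$.
\end{prop}

\begin{proof}
Let $d_j=k_1-k_2$ be the difference along $c_j$, and $d=(d_1,\dots,d_q)\in\Z^q$. As $\rho$ takes values in $G$, the spin structure of $E$ induces one on the interior of $N$. The identifications of Lemma \ref{collar} respect spin structures. The Arf invariants of all boundary tori of $N$ add up to zero, so $\sum d_j$ is even by Lemma \ref{arf}.

Let $\varepsilon_1,\dots,\varepsilon_q$ be the standard basis of $\Z^q$. A turn at an edge $e$ joining a side of $c_j$ to a side of $c_l$ changes $d$ by $\delta_e=\pm\varepsilon_j\pm\varepsilon_l$, the signs being determined by the sides. Consider a hexagon with a boundary segment on $c_j$. Let $e,e'$ be the edges adjacent to this segment and $e''$ the opposite edge. Then
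\[
\delta_e+\delta_{e'}-\delta_{e''}=\pm2\varepsilon_j .
\]
Moreover, the graph with vertices $c_j$ and with the edges of the triangulation is connected. Hence the $\delta_e$ generate the lattice of all vectors with even sum, and there are integers $n_e$ with $d+\sum n_e\delta_e=0$. Since the triangulation is balanced, $\sum w_e\delta_e=0$ for some positive integers $w_e$. Adding a large multiple of $(w_e)$ makes all $n_e$ non-negative.
\end{proof}

\subsection{Closing up}

\begin{proof}[Proof of Theorem \ref{criterion}]
By Proposition \ref{match} and Lemma \ref{collar}, collars of the two tori along $c_j$ are embedded in one manifold $Y=Y(g,k)$. Choose smaller open collars $O_1,O_2$ that are unions of fibres, and let $T_1,T_2$ be their inner boundary tori.

We may compose the embedding of the first collar with a power of $m$, since this does not change the map to $E$. By Lemma \ref{push} we can thus arrange that $Y\setminus O_1\subset O_2$. Then $Z=\ol{O}_1\cap\ol{O}_2$ is a compact region with boundary $T_1\cup T_2$. It lies on the same side of $T_i$ as $O_i$ does. We remove $O_1$ and $O_2$ from $N$ and glue in $Z$ along $T_1$ and $T_2$. The structures agree near these tori. Doing this for every $j$ gives a closed conformally flat manifold $M$.

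The torus $T_1$ is incompressible in $\ol O_2\cong T^2\times[0,1]$, so $Z\cong T^2\times[0,1]$ by \cite[\S3]{Wal}. The orbits of the free circle actions on $T_1$ and $T_2$ are homotopic in $Z$, by Lemma \ref{collar}. These actions therefore extend to a free action on $Z$. So $M$ is a principal circle bundle over the closed surface obtained from $B$ by inserting an annulus for each $c_j$.

To find the holonomy, perform the same gluing equivariantly on $\wt N$, inserting the preimage of $Z$ in $\wt E_{12}$ along each lift of $c_j$. We obtain a $\Pi$-covering of $M$ with a $\rho$-equivariant local diffeomorphism to $E$. It is a circle bundle over a simply connected surface, namely $\wt B$ with strips inserted. Thus the base of $M$ has fundamental group $\Pi$ and can be identified with $\Sigma$ accordingly, and the holonomy is induced by $\rho$. The fibres in the blocks $D_\tau\times S^1$ are standard.
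\end{proof}

\section{Existence of transverse triangulations}

\subsection{Generic representations}

The variety $\mathrm{Hom}(\Pi,Sp(4,\C))$ is defined over $\Q$, and it is irreducible because $Sp(4,\C)$ is simply connected \cite{Li}. Call a point of an irreducible $\Q$-variety {\em generic} if it lies in no proper subvariety defined over $\Q$. The points of $\mathcal R$ are smooth points of the representation variety \cite{Gol84}, so every proper subvariety meets $\mathcal R$ in a null set. Hence almost every $\rho\in\mathcal R$ is generic.

\begin{prop}\label{proximal}
A generic $\rho:\Pi\to G$ maps some non-separating simple closed curve to a proximal element.
\end{prop}

\begin{proof}
Let $a,b$ be standard generators of a handle, and put $A=\rho(a)$, $X=\rho(b)$. The curves $a$ and $ba^n$ are simple and non-separating. Every pair of matrices occurs as the image of $(a,b)$ under some representation, as one can cancel its commutator on a second handle. So $(A,X)$ is a generic pair. In particular each $XA^n$ is generic, and $X$ lies in no proper subvariety of $Sp(4,\C)$ defined over the algebraic closure $K$ of $\Q(A)$.

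The eigenvalues $\lambda^{\pm1},\mu^{\pm1}$ of a generic element of $G$ have $\lambda,\mu$ multiplicatively independent. If the element is not proximal, there are thus two possibilities. Either the eigenvalues are $\ell^{\pm1}e^{\pm \mathrm{i}\phi}$ with $\ell>1$ and $\phi/\pi$ irrational, or they all lie on the unit circle. In both cases,
\begin{equation}\label{positive}
\det(g-1)>0\quad\text{for generic non-proximal }g\in G .
\end{equation}
We may assume that $A$ is not proximal.

{\em First case.} Let $P$ be the spectral projection of $A$ onto the plane $V^+$ belonging to $\ell e^{\pm\mathrm{i}\phi}$. The sequence $\ell^{-n}A^n$ accumulates at $R_\vartheta P$ for every rotation $R_\vartheta$ of $V^+$, with respect to the conformal structure preserved by $A$. The endomorphism $X_0=PX|_{V^+}$ has distinct singular values. Indeed, this is a Zariski open condition on $X$ defined over $K$, and it is non-empty because every automorphism of the Lagrangian plane $V^+$ extends to an element of $G$. Choose $\vartheta$ such that $X_0R_\vartheta$ is symmetric. Its eigenvalues then have distinct moduli, so $XR_\vartheta P$ has a single eigenvalue of maximal modulus. This is an open property, so some $XA^n$ is proximal.

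{\em Second case.} Now $V=V_1\oplus V_2$ is a sum of $A$-invariant symplectic planes, and the closure of $\langle A\rangle$ is a torus $SO(V_1)\times SO(V_2)$. It contains the circle $R_\vartheta=e^{\vartheta J}$, where $J$ is a complex structure compatible with $\w$ and defined over $K$. The loop $XR_\vartheta$ represents twice a generator of $\pi_1(G)=\Z$. On the other hand, every loop in $\{g\in G\mid\det(g-1)\neq0\}$ is contractible in $G$ \cite[\S3]{SZ}. Hence
\[
p(\vartheta)=\det(XR_\vartheta-1)
\]
has a real zero.

The function $e^{2\mathrm{i}\vartheta}p(\vartheta)$ is a polynomial in $e^{\mathrm{i}\vartheta}$ of degree at most four, whose coefficients are polynomials in $X$ over $K$. For $X=X_1\oplus X_2$ with $X_i\in SL(V_i)$ symmetric, of distinct traces $t_i>2$, we get
\[
p(\vartheta)=(2-t_1\cos\vartheta)(2-t_2\cos\vartheta),
\]
which has four distinct zeros. So the zeros are also simple for our generic $X$, and $p$ takes negative values. It follows that $\det(XA^n-1)<0$ for some $n$. By (\ref{positive}), $XA^n$ is proximal.
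\end{proof}

\begin{prop}\label{generic}
A generic $\rho:\Pi\to G$ admits a balanced transverse triangulation.
\end{prop}

\begin{proof}
Let $c$ be a curve as in Proposition \ref{proximal}, represented by $\gamma\in\Pi$. Then $B$ has positive genus and two boundary circles. It contains two disjoint essential arcs, one joining each boundary circle to itself. Complete them to a triangulation. This is balanced: give every edge weight $2$, and then increase the weight of one of the two arcs as needed.

A lifted edge joins two distinct lifts of $c$. Up to the action of $\Pi$ its labels are therefore $\rho(\gamma)^\pm$ and $\rho(\eta)\rho(\gamma)^\pm$, with independent signs and $\eta\notin\langle\gamma\rangle$. Their pairing is a non-zero multiple of a matrix entry of $\rho(\eta)$ in an eigenbasis of $\rho(\gamma)$. Consider the condition that $\rho(\gamma)$ has distinct eigenvalues and that all these entries are non-zero. It is Zariski open and defined over $\Q$, so it suffices to verify it for one representation.

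Take $\mathrm{Sym}^3\rho_0$, where $\rho_0:\Pi\to SL(2,\R)$ is Fuchsian and $\rho_0(\gamma)$ is diagonal. Let $\eta_{ij}$ be the entries of $\rho_0(\eta)$. As $c$ is simple, the axis of $\gamma$ and its image under $\eta$ have disjoint closures. Hence $\eta_{11}\eta_{12}\eta_{21}\eta_{22}>0$. Every entry of $\mathrm{Sym}^3\rho_0(\eta)$ is a non-empty sum, with positive coefficients, of monomials whose ratios are powers of $\eta_{11}\eta_{22}/\eta_{12}\eta_{21}>0$. So no entry vanishes.
\end{proof}

\subsection{Strongly irreducible groups}\label{strong}

Let $\Gamma\subset G$ be a subgroup with strongly irreducible image in $SO_0(2,3)$, and let $H\subset Sp(4,\C)$ be its Zariski closure. By \cite[Theorem 1]{DL}, the identity component of $H$ is $Sp(4,\C)$ or a conjugate of $\mathrm{Sym}^3SL(2,\C)$. The latter group is its own normaliser, since it has no outer automorphisms and contains its centraliser $\{\pm1\}$. So $H$ is connected and acts irreducibly on $\C^4$. The real Zariski closure of $\Gamma$ contains proximal elements. By the theorem of Goldsheid and Margulis \cite{GoMa}, so does $\Gamma$.

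Fix a proximal $\alpha\in\Gamma$. As $H$ is connected and irreducible, the conditions
\begin{equation}\label{open}
\w(\alpha^\epsilon,b\alpha^{\epsilon'})\neq0\ \text{ for all }\epsilon,\epsilon'\in\{+,-\},\qquad \w(\alpha^-,b^2\alpha^+)\neq0
\end{equation}
define a non-empty Zariski open set of elements $b\in H$. Note that the last one holds at $b=1$. We say that $g\in H$ is {\em good for} $v\in\PP(V)$ if $\w(v,gv)\neq0$.

\begin{lem}\label{handle}
Let $b\in\Gamma$ satisfy (\ref{open}) and let $a=\alpha^n$ with $n$ large. Then $\gamma=aba^{-1}b^{-1}$ is proximal, and $a$, $b$, $ab$ are good for both $\gamma^+$ and $\gamma^-$.
\end{lem}

\begin{proof}
Projectively, $\alpha^{\pm n}$ converges to the map $x\mapsto\w(\alpha^\mp,x)\alpha^\pm$. So $\gamma$ converges projectively to
\[
x\longmapsto\w(\alpha^-,b\alpha^-)\,\w(b\alpha^+,x)\,\alpha^+ ,
\]
which has rank one and non-zero trace. Hence $\gamma$ is proximal for large $n$, with $\gamma^+\to\alpha^+$ and $\gamma^-\to b\alpha^+$. By (\ref{open}) we also have
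\[
a^{-1}\gamma^+=ba^{-1}b^{-1}\gamma^+\to b\alpha^-,\qquad a\gamma^-\to\alpha^+,\qquad ab\gamma^-\to\alpha^+ .
\]
The pairs $(a^{-1}\gamma^+,\gamma^+)$, $(\gamma^+,b\gamma^+)$, $(a^{-1}\gamma^+,b\gamma^+)$ thus converge to $(b\alpha^-,\alpha^+)$, $(\alpha^+,b\alpha^+)$, $(b\alpha^-,b\alpha^+)$. The pairs $(\gamma^-,a\gamma^-)$, $(\gamma^-,b\gamma^-)$, $(\gamma^-,ab\gamma^-)$ converge to $(b\alpha^+,\alpha^+)$, $(b\alpha^+,b^2\alpha^+)$, $(b\alpha^+,\alpha^+)$. All six limits are transverse.
\end{proof}

We will use this together with the following description of triangulations. Let the sides of a polygon be paired according to a word $w_1\cdots w_n$, giving a closed oriented surface with one vertex. Removing a disc around the vertex leaves a surface with one boundary circle. Its fundamental group is free on the letters, and the boundary is represented by the word. The sides of the polygon and the diagonals issuing from its initial vertex form the {\em fan triangulation}. If the boundary line stabilised by the word has label $v$, the vertices of the polygon have labels $\rho(w_1\cdots w_j)v$. So the fan is transverse if the images of the letters and of the prefixes $w_1\cdots w_j$, $2\leq j\leq n-2$, are good for $v$. In particular, Lemma \ref{handle} gives a transverse triangulation of a one-holed torus.

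\subsection{Finite covers}

A linear group is {\em neat} if the eigenvalues of each of its elements generate a torsion-free group. Its cyclic subgroups then have connected Zariski closure. Every finitely generated linear group over $\C$ has a neat subgroup of finite index \cite[Chapter VI]{Rag}. The next lemma uses the familiar device, going back to Goldman's twist flows, of interpolating between the powers of a Dehn twist.

\begin{lem}\label{twist}
Let $S$ be a compact oriented surface of positive genus with one boundary circle $\gamma$, and with base point on $\gamma$. Let $\sigma:\pi_1(S)\to G$ have neat image, and let $v\in\PP(V)$ be fixed by $\sigma(\gamma)$. If $\sigma(d)$ is good for $v$ for one non-separating simple arc $d$, then $S$ has a triangulation all of whose edges have images good for $v$.
\end{lem}

\begin{proof}
An arc determines an element of $\pi_1(S)$ up to inversion and multiplication by powers of $\gamma$ on both sides. This ambiguity does not affect goodness. Let $\mathcal O$ be the orbit of $\sigma$ under the mapping class group of $S$ relative to the boundary, and let $\mathcal Z$ be its Zariski closure in $\mathrm{Hom}(\pi_1(S),Sp(4,\C))$.

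We claim that $\mathcal Z$ is irreducible. Some point of the dense orbit $\mathcal O$ lies in only one irreducible component, and hence every point of $\mathcal O$ does. Let $\sigma'\in\mathcal O$ and let $T$ be the Dehn twist along a curve $\delta$. The values of $\sigma'\circ T^n$ on generators are words, independent of $n$, in fixed matrices and in $\sigma'(\delta)^n$. Replacing $\sigma'(\delta)^n$ by an arbitrary element of the connected Zariski closure of $\langle\sigma'(\delta)\rangle$ gives an irreducible subset of $\mathcal Z$ containing $\sigma'$ and $\sigma'\circ T$. So these two points lie in the same component. Dehn twists generate the mapping class group, and the claim follows.

If $S$ has genus $h$, take the fan triangulation for the word $a_1\cdots a_{2h}a_1^{-1}\cdots a_{2h}^{-1}$. All its edges are non-zero in homology, so they are non-separating. Each edge $e$ is therefore the image of $d$ under a mapping class, and the function $\sigma'\mapsto\w(v,\sigma'(e)v)$ does not vanish identically on $\mathcal Z$. By irreducibility, the product of these functions is non-zero at some point $\sigma\circ\varphi$ of $\mathcal O$. The image of the fan under $\varphi$ is the required triangulation.
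\end{proof}

\begin{prop}\label{virtual}
Let $\rho:\Pi\to G$ project to a representation with strongly irreducible image. Then the restriction of $\rho$ to some subgroup of finite index admits a balanced transverse triangulation.
\end{prop}

\begin{proof}
We may assume that $\Gamma=\rho(\Pi)$ is neat. Regard $\Pi$ as a cocompact Fuchsian group. We will use twice that a polynomial which is non-zero at the identity is non-zero at $g^n$ for arbitrarily large $n$, for any invertible matrix $g$. This holds because a Zariski closed subsemigroup of a linear group is a group.

Choose $\alpha\in\Pi$ with $\rho(\alpha)$ proximal, $b_0\in\Pi$ with $\rho(b_0)$ satisfying (\ref{open}) for $\rho(\alpha)$, and $\beta\in\Pi$ whose axis crosses that of $\alpha$. The axis of $b=\beta^nb_0\beta^n$ converges to that of $\beta$. So for a suitable large $n$ it crosses the axis of $\alpha$, and $\rho(b)$ still satisfies (\ref{open}). Let $a$ be a power of $\alpha$ for which Lemma \ref{handle} applies, and put $\gamma=aba^{-1}b^{-1}$ and $v=\rho(\gamma)^-$. The axes of $a$ and $b$ cross and $\gamma$ is hyperbolic, so $\gamma$ has trace less than $-2$. Hence the convex core of $\langle a,b\rangle$ is a one-holed torus $B_1$ with boundary $\gamma$; see \cite{Gol03}.

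Let $D$ be the half-plane bounded by the axis of $\gamma$ on the side away from this core. Choose $\eta_0\in\Pi$ such that $v$ is transverse to both points $\rho(\eta_0)\rho(\alpha)^\pm$. Choose $\beta'\in\Pi$ whose attracting fixed point lies in the interior of the boundary arc of $D$, and whose repelling fixed point is not an endpoint of the axis of $\eta_0\alpha\eta_0^{-1}$. For arbitrarily large $n$ the element $\eta=\beta'^n\eta_0$ has the same transversality property as $\eta_0$. For such large $n$, the closed axis of $\eta\alpha\eta^{-1}$ lies in the interior of a closed half-plane $D'\subset D$ which is disjoint from its translates under $\langle\gamma\rangle$.

Put $d=\eta\alpha^l\eta^{-1}$ with $l$ large. Then $\rho(d)$ is good for $v$, since $\rho(d)v\to\rho(\eta)\rho(\alpha)^+$. Also, $d$ has a pair of ping-pong half-planes inside $D'$. So $\Phi=\langle a,b,d\rangle$ is free of rank three. Its convex core is the union of $B_1$ and a pair of pants having $\gamma$ and $d$ among its boundary curves. This pair of pants contains a simple arc from $\gamma$ to itself representing $d$.

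The subgroup $\Phi$ is a retract of a subgroup of finite index in $\Pi$ \cite{Sco,LR}. By Scott's theorem \cite{Sco}, its convex core embeds in a finite cover $\Sigma'$ corresponding to a possibly smaller subgroup containing $\Phi$. The retraction shows that $d$ is non-zero in $H_1(\Sigma')$. The curve $\gamma$ cuts $\Sigma'$ into $B_1$ and a surface $B_2$ in which the arc $d$ is non-separating.

Label the side of $B_1$ by $\rho(\gamma)^+$ and that of $B_2$ by $v$. Lemmas \ref{handle} and \ref{twist} give transverse triangulations of $B_1$ and $B_2$. Their union is balanced: give each edge on one side the number of edges on the other side as its weight.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{groups}}

\begin{proof}[Proof of Theorem \ref{main}]
Admitting a balanced transverse triangulation is an open condition on $\rho$, as it involves finitely many proximal elements and finitely many inequalities. By Proposition \ref{generic} it holds almost everywhere in $\mathcal R$. So the first part follows from Theorem \ref{criterion}.

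The obstruction to lifting a representation from $SO_0(2,3)$ to $G$ lies in $H^2(\Sigma,\Z/2)$ and vanishes on a double cover. So the second part follows from Proposition \ref{virtual} and Theorem \ref{criterion}.

In the third part, the necessity of a lift is Proposition \ref{lift} in the appendix. Conversely, a lift has the form $\mathrm{Sym}^3\rho_0$ with $\rho_0:\Pi\to SL(2,\R)$ non-elementary. By \cite[Part A]{GKM}, $\Sigma$ has a pants decomposition $c$ such that the fundamental group of each pair of pants is mapped isomorphically onto a Schottky group in $PSL(2,\C)$. The elements $\rho_0(c_j)$ are then hyperbolic. Their symmetric cubes are proximal, and the labels are the cubes $x^3$ of their fixed points $x\in\R P^1$.

Triangulate each pair of pants by three arcs joining distinct boundary circles. This is balanced, with all weights equal to one. The labels $x^3,y^3$ of an edge come from non-commuting elements of a Schottky group, so $x\neq y$. Since $\w(x^3,y^3)$ is a non-zero multiple of $\det(x,y)^3$, the triangulation is transverse, and Theorem \ref{criterion} applies.
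\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
Suppose that a conformal holonomy group in $SO_0(2,3)$ is strongly irreducible. Its Zariski closure normalises the holonomy algebra. Under the irreducible $\mathfrak{so}(1,2)$, the algebra $\mathfrak{so}(2,3)$ is the sum of $\mathfrak{so}(1,2)$ and an irreducible module of dimension seven. The latter is not a subalgebra, since it would be an ideal. So the holonomy algebra is $0$, $\mathfrak{so}(1,2)$ or $\mathfrak{so}(2,3)$. The second case is excluded by \cite{ADL}. In the first, the holonomy group is a quotient of the fundamental group of a closed manifold, and so is finitely generated. In the third it is $SO_0(2,3)$.

The group $SO_0(2,3)$ does occur. Take a small ball in an analytic Lorentzian $3$-manifold with conformal holonomy algebra $\mathfrak{so}(2,3)$ \cite{Ham}, and insert it in a flat torus by a cut-off function.

Now let $\Gamma\subset G$ be the preimage of a finitely generated strongly irreducible group. Take $H$, $a$, $b$, $\gamma$ as in Section \ref{strong}. The set $\Omega\subset H$ of elements that are good for both $\gamma^+$ and $\gamma^-$ is Zariski open and contains $a$, $b$ and $ab$. Write $[x,y]=xyx^{-1}y^{-1}$ and put
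\[
\mathcal U=\{(x,y)\in H\times H\mid x,\ y,\ ax,\ axy,\ axyx^{-1},\ a[x,y]\in\Omega\}.
\]
The last four conditions hold at $(1,1)$, and $H\times H$ is irreducible. So $\mathcal U$ is a non-empty Zariski open set. For each element $g$ of a finite generating set of $\Gamma$ we can therefore choose $x,y\in\Gamma$ such that $(x,y)$ and $(xg,y)$ both lie in $\mathcal U$. We obtain pairs $(x_1,y_1),\dots,(x_n,y_n)\in\mathcal U$ whose entries generate $\Gamma$.

Consider the identity
\[
a\cdot\prod_{i=1}^n\big([x_i,y_i][y_i,x_i]\big)\cdot b\,a^{-1}b^{-1}=\gamma .
\]
Read its left-hand side as a word in which each commutator has its own two letters. This word defines a surface $S$ of genus $2n+1$ with one boundary circle, together with a surjection $\pi_1(S)\to\Gamma$ sending the boundary to $\gamma$. The letters are mapped to $a,b,x_i,y_i$. The prefixes which occur in the fan triangulation are mapped to
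\[
a,\quad ax_i,\quad ax_iy_i,\quad ax_iy_ix_i^{-1},\quad a[x_i,y_i],\quad ab .
\]
All these elements lie in $\Omega$.

Let $\Sigma$ be the double of $S$, and let $\rho:\Pi\to\Gamma$ be induced by the folding map $\Sigma\to S$. Use the fan triangulation on both halves, with the label $\gamma^+$ on one and $\gamma^-$ on the other. This triangulation is transverse, and it is balanced by symmetry. Theorem \ref{criterion} gives a closed conformally flat Lorentzian manifold with conformal holonomy group $\Gamma/\{\pm1\}$.
\end{proof}

\appendix
\section{Appendix: the lifting obstruction}

\begin{prop}\label{lift}
A representation $\Pi\to SO_0(2,3)$ that is realised with standard fibres lifts to $G$.
\end{prop}

\begin{proof}
Let $M\to\Sigma$ be the circle bundle and $\widehat M\cong\R^2\times S^1$ its $\Pi$-covering, on which the developing map is defined. Write $TM$ as the sum of the trivial vertical bundle and the pull-back of $T\Sigma$. A spin structure on $\Sigma$ then gives one on $M$, for which an $S^1$-invariant framing along a fibre lifts to a closed loop.

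By Section \ref{spin} and Definition \ref{standard}, the spin structure pulled back from $E$ to $\widehat M$ has the same property. As the fibre generates $\pi_1(\widehat M)$, the two spin structures on $\widehat M$ are isomorphic. So the action of $\Pi$ lifts to the spin structure pulled back from $E$. Each $\gamma\in\Pi$ acts there through exactly one of the two elements of $G$ lying over its holonomy, because $-1\in G$ acts as the deck transformation. Assigning this element to $\gamma$ defines the required homomorphism $\Pi\to G$.
\end{proof}

\end{document}
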